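\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}^{N-1}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{\bf Bistable waves in quasi-periodic media: existence in all dimensions and sharpness of the Diophantine condition}
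\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bistable reaction-diffusion-advection equations in $\R^N$ whose coefficients are quasi-periodic with length scale $L$. If the frequencies are Diophantine and $L$ is small, we construct a smooth quasi-periodic wave in every direction in which the homogenized speed is nonzero. The wave is unique up to shifts and differs from the homogenized wave by $O(L)$. The oscillations of the coefficients may have any size, and no direction is lost to resonances. For $N\ge2$, the arithmetic condition is also necessary: for any nonresonant frequencies that violate it, and for a generic smooth reaction, there is no moving front with an almost planar interface for generic scales and directions.
\end{abstract}

\section{Introduction and main results}

In a periodic medium, a bistable front typically stays within a bounded distance of a hyperplane that moves at constant speed. The simplest way to destroy periodicity is to superpose periodic structures with incommensurate periods. We ask whether flat fronts survive in such a medium. The equation is
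\begin{equation}\label{equation}
u_t=\nabla\cdot\big(A(\Omega x/L)\nabla u\big)+B(\Omega x/L)\cdot\nabla u+f(\Omega x/L,u),\qquad t\in\R,\ x\in\R^N,
\end{equation}
where $L>0$ and $\Omega$ is a real $d\times N$ matrix. The matrix $A$ and the vector $B$ are $C^\infty$ functions on $\T^d=\R^d/2\pi\Z^d$, which carries the normalized measure. We assume that $Az\cdot z\ge a_0|z|^2$ for some $a_0>0$; the matrix $A$ need not be symmetric. The reaction belongs to
$$\Rc=\big\{f\in C^\infty(\T^d\times[0,1]):\ f(\cdot,0)=f(\cdot,1)=0,\ \ f_u(\cdot,0)<0,\ \ f_u(\cdot,1)<0\big\}.$$
This is an open subset of a Fr\'echet space, hence a Baire space. We extend $f$ to a smooth compactly supported function on $\T^d\times\R$, and fix $\gamma_0>0$ and $\delta_0\in(0,1/2)$ such that
\begin{equation}\label{stable}
f_u(\theta,u)\le-\gamma_0\quad\hbox{if }\ |u|\le\delta_0\ \hbox{ or }\ |u-1|\le\delta_0.
\end{equation}

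We always assume that $\Omega$ is \emph{nonresonant}, that is, $\Omega^Tn\neq0$ for $n\in\Z^d\setminus\{0\}$. We call $\Omega$ \emph{Diophantine} if, for some $\gamma>0$ and some integer $\sigma\geq1$,
\begin{equation}\label{dioph}
|\Omega^Tn|\ge\gamma|n|^{-\sigma}\quad\hbox{for all }\,n\in\Z^d\setminus\{0\}.
\end{equation}
Almost every $\Omega$ is Diophantine. Periodic media correspond to $d=N$ and $\Omega=I_N$. We write $\partial=\Omega^T\nabla_\theta$ and, for $e\in\Sph$, $\tilde\nabla=e\partial_\xi+L^{-1}\partial$.

\begin{definition}\label{def-wave}
A \textbf{quasi-periodic wave} in the direction $e$ is a pair $(\phi,c)$, with $c\in\R$ and $\phi\in C^2(\R\times\T^d;(0,1))$, such that
\begin{equation}\label{profile}
\Fc(\phi,c):=\tilde\nabla\cdot(A(\theta)\tilde\nabla\phi)+B(\theta)\cdot\tilde\nabla\phi+c\,\partial_\xi\phi+f(\theta,\phi)=0\quad\hbox{in }\R\times\T^d,
\end{equation}
and $\phi(-\infty,\theta)=1$, $\phi(+\infty,\theta)=0$ uniformly in $\theta$.
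\end{definition}

The function $u=\phi(x\cdot e-ct,\Omega x/L)$ then solves \eqref{equation}. If $c\ne0$, it belongs to the following wider class, which comes from the theory of transition waves of Berestycki and Hamel \cite{bh}.

\begin{definition}\label{def-planar}
An entire solution $0<u<1$ of \eqref{equation} is an \textbf{almost planar front} in the direction $e$ if there is $\zeta:\R\to\R$ such that, uniformly in $(t,x)$, $u\to1$ as $x\cdot e-\zeta(t)\to-\infty$ and $u\to0$ as $x\cdot e-\zeta(t)\to+\infty$. It is \textbf{moving} if, for some $\Gamma\geq1$ and one choice of sign,
\begin{equation}\label{moving}
s/\Gamma-\Gamma\le\pm\big(\zeta(t+s)-\zeta(t)\big)\le\Gamma s+\Gamma\quad\hbox{for all }\,t\in\R,\ s\ge0.
\end{equation}
\end{definition}

For periodic media, bistable waves were constructed by Xin \cite{xin} for nearly constant coefficients. The small-period regime was treated in \cite{he,dhz,du}, and recently by Ding and Xu \cite{dx} in all dimensions, with general diffusion and advection. See also \cite{dlx} for a one-dimensional phase reduction.

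Matano \cite{ma} extended the notion of traveling wave to quasi-periodic and almost periodic media. The existence theory that followed is essentially one-dimensional. Bistable fronts on the line exist for nearly homogeneous reactions \cite{vv} and under more general quantitative hypotheses \cite{nr,z2}, with no arithmetic condition. Cylinders with a compact cross-section were treated for ignition reactions in \cite{z1}, and time almost periodic equations in \cite{sh}. For one-dimensional Fisher-KPP equations in almost periodic media we refer to \cite{nar,lwzz}; the second paper uses KAM theory.

The situation changes when the medium is not periodic \emph{along} the interface. Distant parts of the interface then see different environments and may drift apart. Zlato\v{s} \cite{z3} discusses this distortion, and shows for ignition reactions that it can rule out fronts in suitably constructed media. To our knowledge, the existence of almost planar bistable fronts in quasi-periodic media of dimension $N\geq2$ has remained open, even for nearly homogeneous or rapidly oscillating coefficients. We solve this problem in these two regimes, and we identify exactly the frequencies for which fronts always exist.

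\subsection{Existence and homogenization of quasi-periodic waves for small $L>0$}

Let $\Omega$ be Diophantine, and let $(\mathbf e_j)$ be the canonical basis of $\R^N$. The cell problems
$$\partial\cdot\big(A(\mathbf e_j+\partial\chi_j)\big)=0\ \hbox{ in }\T^d,\qquad\int_{\T^d}\chi_j=0,$$
have smooth solutions \cite{k78}. Indeed, after adding a small multiple of $\Delta_\theta\chi_j$, energy estimates for the differentiated equation bound $\partial\chi_j$ in every Sobolev space, and \eqref{dioph} then bounds $\chi_j$. Define
$$A^h\mathbf e_j=\int_{\T^d}A(\mathbf e_j+\partial\chi_j),\qquad B^h\cdot\mathbf e_j=\int_{\T^d}B\cdot(\mathbf e_j+\partial\chi_j),\qquad\bar f(u)=\int_{\T^d}f(\theta,u)\,d\theta.$$
As usual, $A^hz\cdot z\ge a_0|z|^2$. We make the following assumption.
\begin{itemize}
\item[\bf (H)] There are $\varphi:\R\to(0,1)$ and $c_*\in\R$ such that $\varphi''+c_*\varphi'+\bar f(\varphi)=0$, $\varphi(-\infty)=1$ and $\varphi(+\infty)=0$.
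\end{itemize}
This holds, for instance, when $\bar f$ has exactly one zero in $(0,1)$, and it implies $\varphi'<0$; see \cite{fm}. The homogenized wave in the direction $e$ is
$$\phi_{0,e}(\xi)=\varphi\big(\xi/\sqrt{A^he\cdot e}\big),\qquad c_{0,e}=c_*\sqrt{A^he\cdot e}-B^h\cdot e.$$

\begin{theorem}\label{theo-exist}
Let $\Omega$ be Diophantine, let {\rm(H)} hold, and let $E\subset\Sph$ be a compact set on which $c_{0,e}\ne0$. There are $L_*,C>0$ such that the following statements hold for all $0<L<L_*$ and all $e\in E$.
\begin{itemize}
\item[{\rm(i)}] There is a quasi-periodic wave $(\phi_{L,e},c_{L,e})$ in the direction $e$, with $c_{L,e}\neq0$, $\phi_{L,e}\in C^\infty(\R\times\T^d)$, $\partial_\xi\phi_{L,e}<0$, and
$$\|\phi_{L,e}-\phi_{0,e}\|_{(H^1\cap L^\infty)(\R\times\T^d)}+|c_{L,e}-c_{0,e}|\le CL.$$
\item[{\rm(ii)}] Every quasi-periodic wave in the direction $e$ has speed $c_{L,e}$, and its profile is a shift of $\phi_{L,e}$ in $\xi$.
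\end{itemize}
\end{theorem}

Some comments follow. If $c_{0,e}$ never vanishes, one can take $E=\Sph$. In contrast with most small-divisor results, no values of $e$ or $L$ are removed. For smooth periodic coefficients we recover \cite[Theorem 1.1]{dx}. The same proof covers weakly heterogeneous media at a fixed scale (Remark \ref{rem-weak}). We do not treat directions with $c_{0,e}=0$, or large oscillations at a large scale.

Our starting point is an idea of Ding and Xu \cite{dx}. The linear part of \eqref{profile} is degenerate. However, after a Fourier transform in $\xi$, the imaginary part of the energy identity controls the missing direction, because $c\neq0$. This estimate does not use the geometry of the torus, so it survives in the quasi-periodic setting, even with an additional Bloch parameter.

The implicit function argument of \cite{he,dhz,dx} does not survive. The linearized operator almost annihilates $\me^{in\cdot\theta}\partial_\xi\phi$ whenever $\Omega^Tn/L$ is small, and these vectors accumulate at $0$ for every $L$ when $d>N$. We therefore use a Nash--Moser scheme with approximate inverses, in the spirit of \cite{ze}, and we solve for the wave and the adjoint kernel simultaneously. The linearized problem is reduced to a scalar operator on $\T^d$. Once this operator and its adjoint both annihilate constants, each off-diagonal matrix entry contains the two small divisors of its row and column as factors, and a Neumann series converges. Conjugation by a kernel element is a classical device in KAM theory for elliptic and lattice equations; see \cite{k83,mo,sl}.

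\subsection{Non-existence of almost planar fronts for non-Diophantine frequencies}

The next result shows that \eqref{dioph} is not an artifact of the method. It excludes all moving almost planar fronts, including those without a profile or a mean speed.

\begin{theorem}\label{theo-non}
Let $N\ge2$, let $\Omega$ be nonresonant and not Diophantine, and fix $A$ and $B$. There is a residual set $\Rc_0\subset\Rc$ with the following property. For each $f\in\Rc_0$, there is a residual set of pairs $(L,e)\in(0,\infty)\times\Sph$ for which \eqref{equation} has no moving almost planar front in the direction $e$.
\end{theorem}

The set $\Rc_0$ contains reactions arbitrarily close to a homogeneous unbalanced cubic. On the line, such reactions have fronts whatever the frequencies \cite{vv,z2}, so the obstruction is multidimensional. Reactions near such a cubic also satisfy (H) with $c_*\neq0$. The two theorems therefore give the following characterization.

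\begin{corollary}
Let $N\ge2$, $A=I_N$ and $B=0$. A nonresonant matrix $\Omega$ is Diophantine if and only if, for every $f\in\Rc$ satisfying {\rm(H)} with $c_*\ne0$, there is $L_*>0$ such that \eqref{equation} has a moving almost planar front in every direction for every $L<L_*$.
\end{corollary}

\noindent{\bf Outline of the paper.} Section 2 contains the linear estimates that involve no loss of derivatives. Section 3 deals with the small divisors and constructs an approximate inverse of the linearized problem. Theorem \ref{theo-exist} is proved in Section 4. Section 5, which is independent of Sections 2--4, proves Theorem \ref{theo-non} by comparison and Baire's theorem.

\section{Uniform estimates for auxiliary linear problems}

In Sections 2--4, the assumptions of Theorem \ref{theo-exist} hold and $0<L\le1$. We omit $e$ from the notation and write $\Cc=\R\times\T^d$ and $k_n=\Omega^Tn/L$. The norm of $H^s(\Cc)$ or $H^s(\T^d)$ is denoted by $\|\cdot\|_s$.

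For a parameter $\eta\in\R^N$, put $\nabla_\eta=\tilde\nabla+i\eta$. Let $(\tau,n)$ be the Fourier variables of $(\xi,\theta)$, and let $\Lambda$ be the Fourier multiplier
$$\Lambda=\big(1+|\tau|+|\tau e+k_n+\eta|^2\big)^{1/2}.$$
For $s\in\Z$, define the spaces $X^s$ and $Y^s$ by the norms
$$\|v\|_{X^s}=\|\Lambda v\|_s,\qquad\|g\|_{Y^s}=\|\Lambda^{-1}g\|_s.$$
Then $X^s\subset H^s\subset Y^s$, and the dual of $X^s$ is $Y^{-s}$. The operators $\nabla_\eta$ and $|\partial_\xi|^{1/2}$ map $X^s$ to $H^s$, and $H^s$ to $Y^s$, with norm at most $1$. All constants below are independent of $L$, of $e\in E$ and of $\eta$.

Fix $\beta=1+\|B\|_\infty^2/a_0$, and set
$$M=\nabla_\eta\cdot A\nabla_\eta+B\cdot\nabla_\eta+c_0\partial_\xi-\beta,\qquad M_h=\nabla_\eta\cdot A^h\nabla_\eta+B^h\cdot\nabla_\eta+c_0\partial_\xi-\beta.$$
The symbol of $M_h$ has modulus comparable to $\Lambda^2$, since $c_0\ne0$. The first lemma is the argument of \cite[Lemma 2.1]{dx}, placed in a space with half a derivative in $\xi$. Such spaces go back to Kaplan \cite{ka}.

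\begin{lemma}\label{lem-M}
For every $s\in\Z$, the operator $M$ and its adjoint $M^*$ are isomorphisms from $X^s$ onto $Y^s$. Their norms and those of their inverses are at most $C_s$.
\end{lemma}

\begin{proof}
Boundedness is clear. Take the Fourier transform in $\xi$ and put $D=i\tau e+L^{-1}\partial+i\eta$. For fixed $\tau$, the form of $-M$ on functions of $\theta$ is
$$\mathfrak a_\tau(z)=(ADz,Dz)-(B\cdot Dz,z)+(\beta-ic_0\tau)\|z\|_0^2,$$
where $(\cdot,\cdot)$ is the inner product of $L^2(\T^d)$. Its real and imaginary parts satisfy
$$\re\mathfrak a_\tau(z)\ge\frac{a_0}2\|Dz\|_0^2+\frac\beta2\|z\|_0^2,\qquad|c_0\tau|\,\|z\|_0^2\le|\operatorname{Im}\mathfrak a_\tau(z)|+C\big(\|Dz\|_0^2+\|z\|_0^2\big).$$
Hence $|\mathfrak a_\tau(z)|\ge C^{-1}\|\Lambda z\|_0^2$. The Lax--Milgram and Plancherel theorems give the case $s=0$, for both $M$ and $M^*$.

Next, $\partial_\xi$ commutes with $M$. The commutator of $M$ with a derivative in $\theta$ is obtained by differentiating $A$ and $B$, so it is bounded from $X^s$ to $Y^s$. Difference quotients and induction give the case $s>0$, and the same argument applies to $M^*$. The case $s<0$ follows by duality.
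\end{proof}

The next lemma is a homogenization estimate in operator norm. We follow the usual corrector method; see \cite{zp}.

\begin{lemma}\label{lem-hom}
Let $s\in\Z$.
\begin{itemize}
\item[{\rm(i)}] Let $b(\xi,\theta)$ be bounded together with all its derivatives and have zero mean in $\theta$. Then $\|bz\|_{Y^s}\le C_{s,b}L\|z\|_{X^s}$.
\item[{\rm(ii)}] If $z=\nabla_\eta v\in X^s$, then $\|M(v+L\chi\cdot z)-M_hv\|_{Y^s}\le C_sL\|z\|_{X^s}$.
\item[{\rm(iii)}] The operator $M^{-1}-M_h^{-1}$ and its adjoint have norm at most $C_sL$ on $H^s(\Cc)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{dioph}, the field $Z=\partial(\partial\cdot\partial)^{-1}b$ is bounded with all its derivatives. Statement (i) follows from
$$bz=L\nabla_\eta\cdot(Zz)-LZ\cdot\nabla_\eta z-L(e\cdot\partial_\xi Z)z.$$

For (ii), set $F_j=A(\mathbf e_j+\partial\chi_j)-A^h\mathbf e_j$ and $b_j=B\cdot(\mathbf e_j+\partial\chi_j)-B^h\cdot\mathbf e_j$. These functions have zero mean, and $\partial\cdot F_j=0$. Summing over $j$, we have
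$$\begin{aligned}M(v+L\chi\cdot z)-M_hv={}&\nabla_\eta\cdot(F_jz_j)+b_jz_j\\&+L\big\{\nabla_\eta\cdot(\chi_jA\nabla_\eta z_j)+\chi_jB\cdot\nabla_\eta z_j+(c_0\partial_\xi-\beta)(\chi_jz_j)\big\}.\end{aligned}$$
Since $\chi_j$ commutes with $|\partial_\xi|^{1/2}$, the braces are bounded in $Y^s$ by $C_s\|z\|_{X^s}$. The term $b_jz_j$ is covered by (i). Finally, the smooth skew-symmetric matrices $S_j^{il}=(\partial\cdot\partial)^{-1}(\partial_lF_j^i-\partial_iF_j^l)$ satisfy $\sum_l\partial_lS_j^{il}=F_j^i$. Therefore $\nabla_\eta\cdot(F_jz_j)=-L\nabla_\eta\cdot(S_j\nabla_\eta z_j)$, and (ii) follows.

For (iii), let $g\in H^s$ and $v=M_h^{-1}g$, so that $\|z\|_{X^s}\le C\|g\|_s$. Then
$$M^{-1}g-v=L\chi\cdot z-M^{-1}\big(M(v+L\chi\cdot z)-M_hv\big),$$
and we apply (ii) and Lemma \ref{lem-M}. The adjoint is handled by duality.
\end{proof}

We turn to the linearization at the homogenized wave. Put $q_0=\bar f'(\phi_0)$ and
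$$H=(A^he\cdot e)\partial_\xi^2+(B^h\cdot e+c_0)\partial_\xi+q_0.$$
The kernel of $H$ is spanned by $\psi_0=-\phi_0'$. The kernel of $H^*$ is spanned by a positive multiple $\psi_0^*$ of $\me^{c_*\xi/\sqrt{A^he\cdot e}}\psi_0$, which we normalize by $\int\psi_0\psi_0^*=1$. Both functions decay exponentially with all their derivatives. Define
$$\pi v=\int_\R v\,\psi_0^*\,d\xi,\qquad\pi_*v=\int_\R v\,\psi_0\,d\xi.$$
We use the following classical facts \cite[Section 5.4]{hen}: $H$ is sectorial on $L^2(\R)$, $0$ is an algebraically simple eigenvalue, and the rest of the spectrum lies in a half-plane $\{\re z\le-{\rm const}<0\}$. Consequently,
\begin{equation}\label{resolvent}
(H-z)^{-1}=-z^{-1}\psi_0\pi+R(z),\qquad\|R(z)\|\le C,\qquad\hbox{for }\re z\ge0,\ z\ne0.
\end{equation}
The bound is uniform in $e$, because changing $e$ only dilates $\xi$. For $k\in\R^N$, set $w(k)=\min\{1,|k|\}$ and
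$$\Lc_h(k)=(e\partial_\xi+ik)\cdot A^h(e\partial_\xi+ik)+B^h\cdot(e\partial_\xi+ik)+c_0\partial_\xi+q_0.$$

\begin{lemma}\label{lem-symbol}
There are $\nu,\kappa>0$ such that $\Lc_h(k)-\nu\psi_0\pi$ has an inverse on $L^2(\R)$, bounded uniformly in $k\in\R^N$, and such that
$$\tf_h(k):=1+\nu\pi\big(\Lc_h(k)-\nu\psi_0\pi\big)^{-1}\psi_0$$
satisfies $\tf_h(0)=0$ and $\re\tf_h(k)\ge\kappa\,w(k)^2$.
\end{lemma}

\begin{proof}
Write $k=\varrho e+k'$, with $k'$ orthogonal to $e$ for the symmetric part of $A^h$. Then
$$\Lc_h(k)=\me^{-i\varrho\xi}(H-z)\me^{i\varrho\xi},\qquad z=A^hk'\cdot k'+i(c_0\varrho-B^h\cdot k').$$
We have $\re z\ge0$. Since $c_0\ne0$, we also have
\begin{equation}\label{z-lower}
|z|^2+\re z\ge C^{-1}|k|^2.
\end{equation}
Let $m(\varrho)=\int\me^{i\varrho\xi}\psi_0\psi_0^*$. For $k\ne0$, \eqref{resolvent} gives
$$\Delta(k):=1-\nu\pi\Lc_h(k)^{-1}\psi_0=1+\nu|m(\varrho)|^2z^{-1}+O(\nu).$$
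Fix $\nu$ so small that the last term has modulus at most $1/2$. Then
$$\re\Delta\ge\tfrac12+\nu|m|^2|z|^{-2}\re z,\qquad|\Delta|\le C(1+|z|^{-1}).$$
The formula for the inverse of a rank-one perturbation now shows that $\Lc_h(k)-\nu\psi_0\pi$ is invertible, uniformly for $k$ away from $0$, and that $\tf_h=1/\Delta$.

At $k=0$, the operator is $H-\nu\psi_0\pi$. It is invertible and maps $\psi_0$ to $-\nu\psi_0$. This gives $\tf_h(0)=0$ and, by perturbation, the uniform bound near $k=0$. Finally,
$$\re\tf_h=\frac{\re\Delta}{|\Delta|^2}\ge\frac{|z|^2+|m|^2\re z}{C(1+|z|)^2}.$$
Since $m(0)=1$, the lower bound follows from \eqref{z-lower}.
\end{proof}

\section{An approximate inverse of the linearized problem}

\subsection{The system for the wave and the adjoint kernel}

From now on $\eta=0$ unless it is displayed, and $\langle\cdot,\cdot\rangle$ is the pairing of $L^2(\Cc)$. Fix an integer $s_0>(d+1)/2$. Our first approximations are
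$$\Phi_L=\phi_0+L(\chi\cdot e)\phi_0',\qquad\Psi_L=-(M^*)^{-1}\big((\beta+q_0)\psi_0^*\big).$$
Since $M_h^*\psi_0^*=-(\beta+q_0)\psi_0^*$, Lemmas \ref{lem-M} and \ref{lem-hom} give
\begin{equation}\label{first}
\|\Phi_L-\phi_0\|_s+\|\Psi_L-\psi_0^*\|_s\le C_sL,\qquad\|\partial_\xi\Phi_L\|_{X^s}+\|\Psi_L\|_{X^s}\le C_s.
\end{equation}
The unknown is a real-valued $U=(v,\varsigma,p,\lambda)\in X^s\times\R\times X^s\times\R$, whose norm is denoted by $|U|_s$. We call $U$ smooth if all these norms are finite. To $U$ we associate
$$\phi=\Phi_L+v,\quad c=c_0+\varsigma,\quad\psi=-\partial_\xi\phi,\quad\psi^*=\Psi_L+p,\quad q=f_u(\theta,\phi),$$
and the linearized operator $\Lc=M+\beta+\varsigma\partial_\xi+q$. We shall solve
$$\Gc(U)=(\Gc_1,\Gc_2):=\big(\Fc(\phi,c),\ \Lc^*\psi^*+\lambda\psi_0^*\big)=0.$$
The norm of $Y^s\times Y^s$ is also written $|\cdot|_s$.

\begin{lemma}\label{lem-G}
For $s\ge s_0$ and $|U|_{s_0},|V|_{s_0}\le1$, we have
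$$|\Gc(0)|_s\le C_sL,\qquad|\Gc(U)|_s\le C_s(1+|U|_s),$$
$$|\Gc'(U)V|_{s_0}\le C|V|_{s_0},\qquad|\Gc(U+V)-\Gc(U)-\Gc'(U)V|_{s_0}\le C|V|_{s_0}^2.$$
\end{lemma}

\begin{proof}
Using the equation for $\phi_0$, we write
$$\Gc_1(0)=[M\Phi_L-M_h\phi_0]+\beta(\Phi_L-\phi_0)+[f(\theta,\Phi_L)-f(\theta,\phi_0)]+[f(\theta,\phi_0)-\bar f(\phi_0)].$$
The first term is $O(L)$ in $Y^s$ by Lemma \ref{lem-hom} (ii), and the next two are $O(L)$ by \eqref{first}. The last term has the form $bz$ of Lemma \ref{lem-hom} (i), with $z=\phi_0(1-\phi_0)$. In the same way,
$$\Gc_2(0)=(\beta+q)(\Psi_L-\psi_0^*)+[q-f_u(\theta,\phi_0)]\psi_0^*+[f_u(\theta,\phi_0)-q_0]\psi_0^*$$
is $O(L)$ in $Y^s$.

The operators $M$, $M^*$ and $\partial_\xi$ are bounded from $X^s$ to $Y^s$, and the terms involving $f$ contain no derivative of the unknowns. The other three estimates are thus the standard product and composition estimates in $H^s(\Cc)$, $s\geq s_0$.
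\end{proof}

We say that a linear map $\mathcal S$, depending on $U$ and acting between two of our scales of spaces, is \emph{tame} if there are an integer $\mu$ and $\delta>0$ such that
$$\|\mathcal Sg\|_s\le C_s\big(\|g\|_{s+\mu}+|U|_{s+\mu}\|g\|_\mu\big)\quad\hbox{for all }s\ge0,$$
whenever $U$ is smooth and $L+|U|_\mu\le\delta$. The norms are those of the relevant scales. Sums and compositions of tame maps are tame. Below, $\mu$ is increased and $\delta$ is decreased finitely many times, independently of $s$. We put $\eps=L+|U|_{s_0+1}$.

Let $\Lc_\eta$ be the operator $\Lc$ with $\tilde\nabla$ replaced by $\nabla_\eta$. Set
$$Q=\beta+q_0-\nu\psi_0\pi,\qquad\Kc_\eta=\Lc_\eta-\nu\psi_0\pi,\qquad\Kc_{h,\eta}=M_h+Q.$$
On the $n$-th Fourier mode, $\Kc_{h,\eta}$ acts as $\Lc_h(k_n+\eta)-\nu\psi_0\pi$. By Lemma \ref{lem-symbol}, its inverse is uniformly bounded on $L^2(\Cc)$.

\begin{lemma}\label{lem-K}
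If $\eps$ is small, then $\Kc_\eta:X^0\to Y^0$ is invertible and
\begin{equation}\label{K-close}
\|\Kc_\eta^{-1}-\Kc_{h,\eta}^{-1}\|_{L^2\to L^2}\le C\eps.
\end{equation}
The inverses of $\Kc_\eta$ and $\Kc_\eta^*$ are tame from $Y^s$ to $X^s$, uniformly in $\eta$.
\end{lemma}

\begin{proof}
The operator $I+M_h^{-1}Q$ has the bounded inverse $I-\Kc_{h,\eta}^{-1}Q$ on $L^2$. By Lemma \ref{lem-hom} (iii), $I+M^{-1}Q$ is also invertible, and
$$(M+Q)^{-1}=(I+M^{-1}Q)^{-1}M^{-1}$$
differs from $\Kc_{h,\eta}^{-1}$ by $O(L)$ on $L^2$. This inverse is bounded from $Y^0$ to $L^2$. It is then bounded from $Y^0$ to $X^0$, since $(M+Q)u=g$ means $u=M^{-1}(g-Qu)$. Moreover,
$$\Kc_\eta-(M+Q)=\varsigma\partial_\xi+[q-f_u(\theta,\phi_0)]+[f_u(\theta,\phi_0)-q_0]$$
has norm $O(\eps)$ from $X^0$ to $Y^0$, by Lemma \ref{lem-hom} (i). A Neumann series gives the invertibility and \eqref{K-close}.

Let $\Kc_\eta u=g\in Y^s$. Difference quotients show that $u\in X^s$. For a derivative $D^\alpha$ of order $s\ge1$ in $(\xi,\theta)$, we have
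$$\|[D^\alpha,\Kc_\eta]u\|_{Y^0}\le C_s\Big(\|u\|_{X^{s-1}}+\sum_{j=1}^s\|q\|_{C^j}\|u\|_{s-j}\Big)\le C_s\big(\|u\|_{X^{s-1}}+\|q\|_{C^s}\|u\|_0\big),$$
by interpolation and the bound $\|q\|_{C^1}\le C$. Also $\|q\|_{C^s}\le C_s(1+|U|_{s+s_0})$. We apply the case $s=0$ to $D^\alpha u$, and interpolate $X^{s-1}$ between $X^0$ and $X^s$. This gives
$$\|u\|_{X^s}\le C_s\big(\|g\|_{Y^s}+|U|_{s+s_0}\|g\|_{Y^0}\big).$$
The adjoint is invertible for $s=0$ by duality, and the same commutator argument applies to it.
\end{proof}

\subsection{Reduction to the torus and small divisors}

Write $\Kc=\Kc_0$, and let $\omega=\pi\psi$ and $\omega^*=\pi_*\psi^*$. By \eqref{first}, both functions equal $1+O(\eps)$ in $L^\infty(\T^d)$. Multiplication by them or by their reciprocals is tame. For functions $h$ on $\T^d$, define
\begin{equation}\label{def-T}
\Tc h=\omega^*\big(\omega h+\nu\pi\Kc^{-1}(\psi_0\omega h)\big).
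\end{equation}
Its adjoint is $\Tc^*h=\omega\big(\omega^*h+\nu\pi_*(\Kc^*)^{-1}(\psi_0^*\omega^*h)\big)$. Put $r=\Lc\psi$ and $r^*=\Lc^*\psi^*$. Then
\begin{equation}\label{K-psi}
\Kc\psi=r-\nu\psi_0\omega,\qquad\Kc^*\psi^*=r^*-\nu\psi_0^*\omega^*,
\end{equation}
and therefore
\begin{equation}\label{rho}
\rho:=\Tc1=\omega^*\pi\Kc^{-1}r,\qquad\rho^*:=\Tc^*1=\omega\,\pi_*(\Kc^*)^{-1}r^*.
\end{equation}
The following lemma is the main step of the proof.

\begin{lemma}\label{lem-T}
If $L+|U|_\mu\le\delta$, then $\Tc=\Tc_1+\Tc_2$, where $\Tc_1$ and $\Tc_2$ are real operators with the following properties.
\begin{itemize}
\item[{\rm(i)}] $\Tc_1$ and $\Tc_1^*$ have tame right inverses on the functions with zero mean.
\item[{\rm(ii)}] $\Tc_2$ and $\Tc_2^*$ have norm at most $C(\|\rho\|_{s_0+d}+\|\rho^*\|_{s_0+d})$ on $H^{s_0}(\T^d)$.
\end{itemize}
\end{lemma}

\begin{proof}
We divide the proof into three steps.

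{\bf Step 1:} The symbol of $\Tc$.

Conjugation by $\me^{in\cdot\theta}$ turns $\Kc$ into $\Kc_{k_n}$. Hence $\Tc\me^{in\cdot\theta}=\tf(\theta,k_n)\me^{in\cdot\theta}$, where
$$\tf(\cdot,\eta)=\omega^*\big(\omega+\nu\pi\Kc_\eta^{-1}(\psi_0\omega)\big),\qquad\eta\in\R^N.$$
Let $\tf_m(\eta)$ be the $m$-th Fourier coefficient of $\tf(\cdot,\eta)$. The matrix of $\Tc$ in the Fourier basis is $\Tc_{n+m,n}=\tf_m(k_n)$. Since the coefficients of the equation are real, $\tf_{-m}(-\eta)$ is the complex conjugate of $\tf_m(\eta)$.

The operator $\Kc_\eta$ is a quadratic polynomial in $\eta$, and its $\eta$-derivatives are uniformly bounded from $X^s$ to $Y^s$. We differentiate $\Kc_\eta^{-1}$ up to three times and use Lemma \ref{lem-K}. With $\langle m\rangle=1+|m|$, this gives
\begin{equation}\label{t-high}
\|\tf_m\|_{C^3(\R^N)}\le C_s\langle m\rangle^{-s}(1+|U|_{s+\mu})\quad\hbox{for all }s\ge0.
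\end{equation}
The same argument for $\Kc_{h,\eta}$ shows that $\|\tf_h\|_{C^3(\R^N)}\le C$. On the other hand, \eqref{K-close} gives $\sup_\eta\|\tf(\cdot,\eta)-\tf_h(\eta)\|_0\le C\eps$. We now use the inequality $\|F\|_{C^2}\le C\|F\|_{C^0}^{1/3}\|F\|_{C^3}^{2/3}$, together with \eqref{t-high} for the fixed value $s=2(d+\sigma)$. After increasing $\mu$, we obtain
\begin{equation}\label{t-small}
\|\tf_0-\tf_h\|_{C^2}+\sum_{m\ne0}|m|^\sigma\|\tf_m\|_{C^1}\le C\eps^{1/3}.
\end{equation}

{\bf Step 2:} The decomposition.

The column and the row of $\Tc$ with index $0$ are given by $\rho$ and $\rho^*$. More precisely,
$$\tf_m(0)=\hat\rho(m),\qquad\tf_m(-k_m)=\hat\rho^*(m).$$
Define
$$(\Tc_2)_{n+m,n}=\begin{cases}\tf_m(0)&\hbox{if }|k_n|\le|k_{n+m}|,\\ \tf_m(-k_m)&\hbox{otherwise,}\end{cases}\qquad\Tc_1=\Tc-\Tc_2.$$
Both operators are real. The entries of $\Tc_2$ are bounded by $|\hat\rho(m)|+|\hat\rho^*(m)|$, so (ii) follows from Young's inequality.

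Write $w_n=w(k_n)$. Since $k_n-(-k_m)=k_{n+m}$, the mean value theorem gives
$$|(\Tc_1)_{n+m,n}|\le C\|\tf_m\|_{C^1}\min\{w_n,w_{n+m}\}.$$
In particular, the row and the column of $\Tc_1$ with index $0$ vanish. For $m\ne0$, the triangle inequality and \eqref{dioph} give
$$2\max\{w_n,w_{n+m}\}\ge w_m\ge C^{-1}|m|^{-\sigma}.$$
Consequently,
\begin{equation}\label{off}
|(\Tc_1)_{n+m,n}|\le C|m|^\sigma\|\tf_m\|_{C^1}\,w_n\,w_{n+m}\qquad\hbox{for }m\ne0.
\end{equation}

The diagonal entries are $(\Tc_1)_{n,n}=\tf_0(k_n)-\tf_0(0)$. The function $F=\re(\tf_0-\tf_h)$ is even. Thus \eqref{t-small} implies $|F(\eta)-F(0)|\le C\eps^{1/3}w(\eta)^2$. By Lemma \ref{lem-symbol}, for small $\eps$,
\begin{equation}\label{diag}
\re(\Tc_1)_{n,n}\ge\tfrac\kappa2\,w_n^2.
\end{equation}

{\bf Step 3:} Inversion.

Let $\hat y(0)=0$. We solve $\Tc_1h=y$ with $\hat h(0)=0$, in the unknowns $x_n=w_n\hat h(n)$, $n\ne0$. Multiply the $n$-th equation by $w_n/(\Tc_1)_{n,n}$. By \eqref{off} and \eqref{diag}, the system becomes $x+\mathcal Ex=\tilde y$, where $\mathcal E$ has zero diagonal and
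$$|\tilde y_n|\le Cw_n^{-1}|\hat y(n)|,\qquad|\mathcal E_{n+m,n}|\le b_m:=C|m|^\sigma\|\tf_m\|_{C^1}.$$
By \eqref{t-small}, $\sum_mb_m\le1/2$ for small $\eps$. The Neumann series therefore converges, and $|x|\le\sum_{j\ge0}b^{*j}*|\tilde y|$, where $b^{*j}$ is the $j$-fold convolution. For $j\ge1$,
$$\sum_m\langle m\rangle^sb^{*j}_m\le j^{s+1}2^{1-j}\sum_m\langle m\rangle^sb_m\le C_sj^{s+1}2^{-j}(1+|U|_{s+\mu}),$$
by \eqref{t-high} with a larger $\mu$. Young's inequality and the bound $w_n^{-1}\le C|n|^\sigma$ now give
$$\|h\|_s\le C_s\big(\|y\|_{s+2\sigma}+|U|_{s+\mu}\|y\|_\sigma\big).$$
The estimates \eqref{off} and \eqref{diag} also hold for $\Tc_1^*$, with $m$ replaced by $-m$ in $\tf_m$. This proves (i).
\end{proof}

We can now solve the Newton equation up to a quadratic error.

\begin{lemma}\label{lem-newton}
There are an integer $\mu\geq1$ and $\delta\in(0,1)$ with the following property. If $U$ is smooth and $L+|U|_{s_0+\mu}\le\delta$, then there is a smooth $V$ such that
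\begin{align}
|V|_s&\le C_s\big(|\Gc(U)|_{s+\mu}+|U|_{s+\mu}|\Gc(U)|_\mu\big)\quad\hbox{for all }s\ge0,\label{V-tame}\\
|\Gc(U)+\Gc'(U)V|_{s_0}&\le C|\Gc(U)|_{s_0+\mu}^2.\label{V-quad}
\end{align}
\end{lemma}

\begin{proof}
Write $\Gc=\Gc(U)$. The coefficients of \eqref{profile} do not depend on $\xi$, so $r=-\partial_\xi\Gc_1$. Also $r^*=\Gc_2-\lambda\psi_0^*$. The identity $\langle r^*,\psi\rangle=\langle\psi^*,r\rangle$ reads
$$\lambda\langle\psi_0^*,\psi\rangle=\langle\Gc_2,\psi\rangle-\langle\psi^*,r\rangle.$$
Since $\langle\psi_0^*,\psi\rangle=1+O(\eps)$, we get $|\lambda|\le C|\Gc|_1$. Together with \eqref{rho} and Lemma \ref{lem-K}, this yields
\begin{equation}\label{r-small}
\|r\|_{Y^0}+\|r^*\|_{Y^0}+\|\rho\|_{s_0+d}+\|\rho^*\|_{s_0+d}\le C|\Gc|_{s_0+\mu}.
\end{equation}

Let $g$ satisfy $\langle g,\psi^*\rangle=0$. We solve $\Lc u=g$ approximately. Put $y=\omega^*\pi\Kc^{-1}g$. By \eqref{K-psi},
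$$\hat y(0)=\langle\Kc^{-1}g,\psi_0^*\omega^*\rangle=\nu^{-1}\langle\Kc^{-1}g,r^*\rangle.$$
Use Lemma \ref{lem-T} to solve $\Tc_1h=y-\hat y(0)$, and set $u=\Kc^{-1}(g-\nu\psi_0\omega h)$. The map $g\mapsto u$ is tame. By \eqref{def-T},
$$\Lc u-g=\nu\psi_0(\pi u-\omega h)=\nu\psi_0\,\frac{y-\Tc h}{\omega^*}=\nu\psi_0\,\frac{\hat y(0)-\Tc_2h}{\omega^*}.$$
Lemma \ref{lem-T} (ii) and \eqref{r-small} then give
\begin{equation}\label{L-error}
\|\Lc u-g\|_{Y^{s_0}}\le C|\Gc|_{s_0+\mu}\|g\|_{Y^{s_0+\mu}}.
\end{equation}
Exchanging the roles of the starred and unstarred objects, we solve $\Lc^*u^*=g^*$ with the same estimates whenever $\langle g^*,\psi\rangle=0$.

For $V=(\dot v,\dot\varsigma,\dot p,\dot\lambda)$, we have
$$\Gc'(U)V=\big(\Lc\dot v-\dot\varsigma\psi,\ \ \Lc^*\dot p+\dot\lambda\psi_0^*-\dot\varsigma\partial_\xi\psi^*+f_{uu}(\theta,\phi)\dot v\psi^*\big).$$
Since $\langle\psi,\psi^*\rangle=1+O(\eps)$, we can choose $\dot\varsigma$ so that $g=-\Gc_1+\dot\varsigma\psi$ is orthogonal to $\psi^*$. We take $\dot v=u$. Next, we choose $\dot\lambda$ so that
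$$g^*=-\Gc_2-\dot\lambda\psi_0^*+\dot\varsigma\partial_\xi\psi^*-f_{uu}(\theta,\phi)\dot v\psi^*$$
is orthogonal to $\psi$, and we take $\dot p=u^*$. Each of these operations is tame, which proves \eqref{V-tame}. Finally, \eqref{V-quad} follows from \eqref{L-error} and its adjoint version, after a last increase of $\mu$.
\end{proof}

\section{Existence of quasi-periodic waves: Proof of Theorem \ref{theo-exist}}

\begin{proof}[Proof of Theorem {\rm\ref{theo-exist}}]
Fix $\mu$ and $\delta$ as in Lemma \ref{lem-newton}, and put $s_1=s_0+\mu$ and $s_2=s_1+9\mu$.

{\bf Step 1:} We solve $\Gc(U)=0$.

By Lemma \ref{lem-G}, $|\Gc(0)|_{s_1}\le C_*L$ for some $C_*$. Set
$$K_0=(C_*L)^{-1/(3\mu)},\qquad K_{j+1}=K_j^{3/2}.$$
Let $S_j$ be the Fourier truncation to $|(\tau,n)|\le K_j$, acting as the identity on the scalar components. Starting from $U_0=0$, define $U_{j+1}=U_j+S_jV_j$, where $V_j$ is given by Lemma \ref{lem-newton} at $U_j$. We claim that, for small $L$ and all $j$,
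\begin{equation}\label{induction}
|\Gc(U_j)|_{s_1}\le K_j^{-3\mu},\qquad1+|U_j|_{s_2}\le K_j^{3\mu},\qquad L+|U_j|_{s_1}\le\delta.
\end{equation}
This holds for $j=0$. Assume that it holds up to $j$. By \eqref{V-tame},
\begin{equation}\label{increment}
|V_j|_{s_0}\le CK_j^{-3\mu},\qquad|S_jV_j|_{s_1}\le CK_j^{-2\mu}.
\end{equation}
Summing the second estimate gives $|U_{j+1}|_{s_1}\le CK_0^{-2\mu}$, and hence the third inequality in \eqref{induction}. For $s\ge s_1$, \eqref{V-tame} and Lemma \ref{lem-G} give $|V_j|_{s-\mu}\le C_s(1+|U_j|_s)$. Therefore
\begin{equation}\label{growth}
1+|U_{j+1}|_s\le C_sK_j^\mu(1+|U_j|_s).
\end{equation}
In particular, $1+|U_{j+1}|_{s_2}\le CK_j^{4\mu}\le K_{j+1}^{3\mu}$ when $K_0$ is large.

Since $s_2-\mu-s_0=9\mu$, we have $|(I-S_j)V_j|_{s_0}\le CK_j^{-9\mu}K_j^{3\mu}$. Together with \eqref{V-quad} and Lemma \ref{lem-G}, this gives $|\Gc(U_{j+1})|_{s_0}\le CK_j^{-6\mu}$. Splitting the frequencies at $K_j$, we obtain
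$$|\Gc(U_{j+1})|_{s_1}\le CK_j^\mu|\Gc(U_{j+1})|_{s_0}+CK_j^{-9\mu}|\Gc(U_{j+1})|_{s_2}\le CK_j^{-5\mu}\le K_{j+1}^{-3\mu}.$$
This proves \eqref{induction}.

By \eqref{increment}, $U_j$ converges to a zero $U$ of $\Gc$, with
\begin{equation}\label{U-small}
|U|_{s_0}\le CL,\qquad|U|_{s_1}\le CL^{2/3}.
\end{equation}
For each $s\geq s_1$, iteration of \eqref{growth} gives $1+|U_j|_s\le C_s^jK_j^{2\mu}\le C_s'K_j^{3\mu}$. Hence $|S_jV_j|_s\le C_s''K_j^{4\mu}$. Interpolating with \eqref{increment}, we see that the increments are $O(K_j^{-\mu/2})$ in the norm of index $(3s_1+s)/4$. Thus $U$ is smooth.

The corresponding pair $(\phi,c)$ solves \eqref{profile}, and $\phi-\phi_0\in H^s(\Cc)$ for all $s$. In particular, $\phi$ has the required limits and $\psi\to0$ as $|\xi|\to\infty$. The estimate in (i) follows from \eqref{first} and \eqref{U-small}, and it implies $c\neq0$ for small $L$.

{\bf Step 2:} We show that $\partial_\xi\phi<0$ and $0<\phi<1$.

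Choose $R$ so that $\phi_0$ is within $\delta_0/2$ of $0$ or $1$ for $|\xi|\ge R$. By \eqref{U-small} and \eqref{stable}, for small $L$ we have $\psi>0$ for $|\xi|\le R$, and $q<0$ for $|\xi|\ge R$. At a negative minimum of $\psi$, we would have $0=\Lc\psi\ge q\psi>0$. Hence $\psi\ge0$.

Suppose that $\psi(\xi_*,\theta_*)=0$. The function $\psi(\xi_*+x\cdot e-ct,\theta_*+\Omega x/L)$ is a nonnegative solution of a uniformly parabolic linear equation, and it vanishes at $(t,x)=(0,0)$. By the strong maximum principle, it vanishes for all $t\le0$ and all $x$. This contradicts the positivity of $\psi$ for $|\xi|\le R$. So $\psi>0$, and the limits of $\phi$ give $0<\phi<1$. Statement (i) is proved.

{\bf Step 3:} We prove (ii) by the sliding method, as in \cite[Section 5]{dx}.

Let $(\tilde\phi,\tilde c)$ be another wave, and assume that $\tilde c\ge c$. In the opposite case one slides from below. Choose $R$ so that $\tilde\phi\le\delta_0$ for $\xi\ge R$ and $\tilde\phi\ge1-\delta_0$ for $\xi\le-R$. Let $\xi_0$ be the smallest number such that
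$$z:=\phi(\cdot-\xi_0,\cdot)-\tilde\phi\ge0\quad\hbox{on }[-R,R]\times\T^d.$$
Then $z$ vanishes at some point $(\xi_*,\theta_*)$, and
\begin{equation}\label{sliding}
\tilde\nabla\cdot(A\tilde\nabla z)+B\cdot\tilde\nabla z+\tilde c\,\partial_\xi z+\tilde qz=(\tilde c-c)\partial_\xi\phi(\cdot-\xi_0,\cdot)\le0,
\end{equation}
where $\tilde q$ is a difference quotient of $f$. At any point where $z<0$, the monotonicity of $\phi$ places both profiles in $[0,\delta_0]$, or both in $[1-\delta_0,1]$. So $\tilde q<0$ there, and $z$ has no negative minimum. Hence $z\ge0$ in $\Cc$.

The strong maximum principle now gives
$$z(\xi_*+x\cdot e-\tilde ct,\theta_*+\Omega x/L)=0\quad\hbox{for all }t\le0,\ x\in\R^N.$$
By \eqref{sliding}, $\tilde c=c$. Since $c\ne0$ and $\Omega$ maps every half-space onto a dense subset of $\T^d$, these points are dense in $\Cc$. Therefore $z\equiv0$.
\end{proof}

\begin{remark}\label{rem-weak}{\rm
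The smallness of $L$ is used only through Lemma \ref{lem-hom} and \eqref{first}. Suppose instead that $L=1$ and
$$(A,B,f)=(A^h,B^h,\bar f)+\epsilon\,(A_1,B_1,f_1),$$
where the first triple is independent of $\theta$ and satisfies our assumptions, and the second is smooth with $f_1(\cdot,0)=f_1(\cdot,1)=0$. Then $M-M_h$ has norm $O(\epsilon)$ from $X^s$ to $Y^s$. Likewise, $f(\theta,\phi_0)-\bar f(\phi_0)$ is $O(\epsilon)$ in $H^s$, and $f_u(\theta,\phi_0)-q_0$ is $O(\epsilon)$ in $C^s$. Taking $\Phi_L=\phi_0$, the same proof gives Theorem \ref{theo-exist} with $|\epsilon|$ in place of $L$. This extends the existence theorem of Xin \cite{xin} to smooth Diophantine media.}
\end{remark}

\section{Non-existence of almost planar fronts: Proof of Theorem \ref{theo-non}}

In this section $N\ge2$, and $\Omega$ is nonresonant and not Diophantine. We write $\mathcal A$ for the linear operator on the right-hand side of \eqref{equation}. The substitution $u\mapsto1-u$ replaces $f$ by $-f(\theta,1-u)$, $e$ by $-e$, and $\zeta$ by $-\zeta$. It induces homeomorphisms of $\Rc$ and $\Sph$, so it suffices to exclude the fronts with the plus sign in \eqref{moving}.

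For an integer $\Gamma\ge1$, let $\Zc_\Gamma$ be the set of $(f,L,e)\in\Rc\times(0,\infty)\times\Sph$ for which there are an entire solution $0\le u\le1$ and a $\Gamma$-Lipschitz function $\zeta$ such that
\begin{equation}\label{class}
\begin{gathered}
\zeta(0)=0,\qquad\zeta(t+s)-\zeta(t)\ge s/\Gamma-\Gamma\quad\hbox{for }t\in\R,\ s\ge0,\\
u\le\Gamma\me^{-(x\cdot e-\zeta(t))/\Gamma},\qquad1-u\le\Gamma\me^{(x\cdot e-\zeta(t))/\Gamma}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem-closed}
Each set $\Zc_\Gamma$ is closed. If \eqref{equation} has an almost planar front in the direction $e$ satisfying \eqref{moving} with the plus sign, then $(f,L,e)\in\Zc_\Gamma$ for some $\Gamma$.
\end{lemma}

\begin{proof}
Closedness follows from interior parabolic estimates and the Arzel\`a--Ascoli theorem.

Given a front, replace $\zeta$ by the linear interpolation of its values at the integers. This changes $\zeta$ by a bounded amount and makes it Lipschitz, with some constant $\Gamma_1$. After a shift in time, $\zeta(0)=0$. Choose $W$ so that $u\le\delta_0$ for $x\cdot e\ge\zeta(t)+W$. Fix $t_0$, and put
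$$y=x\cdot e-\zeta(t_0)-W-\Gamma_1(t_0-t).$$
In the region $\{t\le t_0,\ y\ge0\}$, we have $u\le\delta_0$, and hence $u_t\le\mathcal Au-\gamma_0u$. For small $\alpha>0$, independent of $t_0$, and for any $t_1<t_0$, the function $\delta_0\me^{-\alpha y}+\delta_0\me^{-\gamma_0(t-t_1)}$ is a supersolution of this linear equation. It dominates $u$ for $y=0$ and for $t=t_1$. We compare and let $t_1\to-\infty$, which gives $u\le\delta_0\me^{-\alpha y}$ in the region. Taking $t=t_0$ yields the bound on $u$ in \eqref{class} for large $\Gamma$. The bound on $1-u$ is obtained in the same way.
\end{proof}

Since \eqref{dioph} fails, there are $n_j\in\Z^d\setminus\{0\}$ with $0<|\Omega^Tn_j|\le j^{-1}|n_j|^{-j}$. Call a direction $e$ \emph{admissible} if $\Omega^Tn_j\notin\R e$ for infinitely many $j$. At most two directions are not admissible.

\begin{lemma}\label{lem-nowhere}
If $L>0$ and $e$ is admissible, then the closed set $\{f\in\Rc:(f,L,e)\in\Zc_\Gamma\}$ has empty interior.
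\end{lemma}

\begin{proof}
Let $(f,L,e)\in\Zc_\Gamma$, with associated pair $(u,\zeta)$. We only consider the indices $j$ with $\Omega^Tn_j\notin\R e$. Set
$$a=a_j=|\Omega^Tn_j|^{1/3},\qquad f_j(\theta,u)=f(\theta,u)+a\cos(n_j\cdot\theta)\,u(1-u).$$
Then $f_j\to f$ in $\Rc$, because $a_j|n_j|^r\to0$ for every $r$. Suppose that $(f_j,L,e)\in\Zc_\Gamma$ for infinitely many $j$, with associated pairs $(v,\tilde\zeta)=(v_j,\tilde\zeta_j)$. We shall reach a contradiction. The constants below are independent of $j$.

Let $k=\Omega^Tn_j/L$. Since $k\notin\R e$, there are points $x_\pm\in e^\perp$ with $\cos(k\cdot x_\pm)=\pm1$. Put
$$R=|k|^{-1}=La^{-3},\qquad T=a^{-2}.$$
Then $\pm\cos(k\cdot x)\ge1/2$ in the ball $B_R(x_\pm)$. The idea is that $v$ runs ahead of $u$ in the first ball and falls behind it in the second.

The derivative $u_t$ is bounded, by parabolic estimates. Choose $\alpha>0$, and then $\kappa_1>0$, so that
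$$\kappa_1\|u_t\|_\infty\le\gamma_0\alpha,\qquad\kappa_1\|u_t\|_\infty+\alpha\|f_u\|_\infty\le\delta_0/8.$$
By \eqref{class}, there is $t_0=O(|\ln a|)$ with $t_0>0$ and $\pm\zeta(\pm t_0)\ge2\Gamma\ln(\Gamma/(\alpha a))$. Define
$$\underline u(t,x)=u\big((1+\kappa_1a)t-t_0,x\big)-\alpha a.$$
We have $\underline u(0,\cdot)\le v(0,\cdot)$. Indeed, by \eqref{class} and the choice of $t_0$, at every point either $u(-t_0,x)\le\alpha a$ or $v(0,x)\ge1-\alpha a$.

At the points of $\R\times B_R(x_+)$ where $\underline u>0$, omitting the argument $\Omega x/L$, we have
$$\underline u_t-\mathcal A\underline u-f_j(\underline u)\le\kappa_1a\|u_t\|_\infty+f(\underline u+\alpha a)-f(\underline u)-\tfrac a2\,\underline u(1-\underline u).$$
For large $j$, the right-hand side is nonpositive. If $\underline u\le\delta_0/2$ or $\underline u\ge1-\delta_0$, this follows from \eqref{stable} and the first condition on $\kappa_1$. Otherwise $\underline u(1-\underline u)\ge\delta_0/4$, and we use the second condition.

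Thus $z=\underline u-v$ satisfies $z_t\le\mathcal Az+Cz$ at the points of $\R\times B_R(x_+)$ where it is positive. Moreover, $z\le1$ and $z(0,\cdot)\le0$. For a large constant $C_1$, the maximum principle gives
\begin{equation}\label{local}
\underline u-v\le\exp\Big(C_1t+\sqrt{1+|x-x_+|^2}-R\Big)\quad\hbox{in }[0,T]\times B_R(x_+).
\end{equation}
Put $T'=(1+\kappa_1a)T-t_0$, and take $x=x_++\big(\zeta(T')-\Gamma\ln(4\Gamma)\big)e$. Then $u(T',x)\ge3/4$ by \eqref{class}, and $|x-x_+|\le CT$. Since $R/T\to\infty$, \eqref{local} gives $v(T,x)\ge1/2$ for large $j$. The bound \eqref{class} for $v$ then implies $\tilde\zeta(T)\ge\zeta(T')-C$. Consequently,
\begin{equation}\label{ahead}
\tilde\zeta(T)-\zeta(T)\ge\Gamma^{-1}\big(\kappa_1a^{-1}-t_0\big)-C\longrightarrow+\infty\quad\hbox{as }j\to\infty.
\end{equation}

In $B_R(x_-)$, the same computation with the signs reversed shows that $u((1-\kappa_1a)t+t_0,x)+\alpha a$ is a supersolution for $f_j$ wherever it is less than $1$. It lies above $v$ at $t=0$. Arguing as before, we obtain
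$$\tilde\zeta(T)\le\zeta\big((1-\kappa_1a)T+t_0\big)+C.$$
Hence $\tilde\zeta(T)-\zeta(T)\to-\infty$, which contradicts \eqref{ahead}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{theo-non}}]
Since $N\ge2$, there is a countable dense set $\mathcal D\subset(0,\infty)\times\Sph$ of pairs $(L,e)$ with $e$ admissible. By Lemma \ref{lem-nowhere}, the reactions $f$ such that $(f,L,e)\notin\Zc_\Gamma$ for all $\Gamma$ and all $(L,e)\in\mathcal D$ form a residual subset of $\Rc$. For such an $f$, each set $\{(L,e):(f,L,e)\in\Zc_\Gamma\}$ is closed and disjoint from $\mathcal D$, hence nowhere dense. By Lemma \ref{lem-closed}, outside the union of these sets there is no almost planar front satisfying \eqref{moving} with the plus sign. The substitution $u\mapsto1-u$ gives the same conclusion for the minus sign, and we intersect the corresponding residual sets.
\end{proof}

\end{document}
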